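# A short proof for congruency-constrained TU feasibility, for every prime power modulus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nägele, Santiago and Zenklusen gave a strongly polynomial randomized algorithm for finding an integer solution of a totally unimodular system subject to a congruence modulo 3. More generally, their algorithm handles a fixed prime modulus when at most two residues are forbidden. We give a short proof of this theorem. The proof works for every fixed prime power modulus and every set of residues. It computes a small set of integer points that detects every nonzero function of low degree. Such sets can be glued directly along Seymour's decomposition.

## 1. Introduction

Given a totally unimodular (TU) matrix $T\in\mathbb Z^{k\times n}$, vectors $b\in\mathbb Z^k$ and $\gamma\in\mathbb Z^n$, and a set $R$ of residues modulo $m$, we want to solve

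$$Tx\le b,\qquad \gamma^\top x\in R \pmod m,\qquad x\in\mathbb Z^n. \tag{1}$$

**Previous results.** For $m=2$, the problem was solved by Veselov and Chirkov [VC], and its optimization version by Artmann, Weismantel and Zenklusen [AWZ]. Nägele, Santiago and Zenklusen [NSZ, Theorems 1 and 2] gave a strongly polynomial randomized algorithm for $m=3$, and more generally for fixed prime $m$ and $|R|\ge m-2$. Nägele, Nöbel, Santiago and Zenklusen [NNSZ] extended that method to any fixed finite abelian group with at most three forbidden elements. This settles $m\le4$. To my knowledge, these are the only proofs for $m=3$, and the case of a single residue modulo 5 was open.

**Theorem 1.** *Fix a prime power $m$. There is a strongly polynomial randomized algorithm for (1), with $R$ arbitrary. If (1) is infeasible, the algorithm says so. Otherwise it finds a solution with probability at least $1-2^{-n}$.*

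Reducing an integer modulo $m$ counts as one arithmetic operation. Theorem 1 contains both forms of the main theorem of [NSZ].

**What is new.** The earlier proofs follow the residues through Seymour's decomposition. At each sum they study the pattern of residues that one side can attain, and they recurse in a hierarchy of problems with growing $R$. In [NSZ] this takes sharp proximity and flatness bounds, an averaging lemma, the Cauchy–Davenport inequality, and a case analysis of pattern shapes. The base cases are then reduced to exact-length circulations and to congruency-constrained submodular minimization.

None of these steps appears here. We compute a *test set*: a polynomial-size set of integer points such that a low-degree function vanishing on it vanishes on all integer points of the polytope. This set does not depend on $\gamma$ or $R$. The indicator of the congruence has low degree, so the test set contains a solution if there is one.

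The key choice is to measure degree in *triangles* rather than in variables. With this choice, test sets glue along sums without any loss of degree (Lemma 5), and one pass up the decomposition tree suffices.

Beyond textbook polyhedral theory, we use Seymour's theorem, Tardos's algorithm [Tar], and the Schwartz–Zippel lemma. No lemma of [NSZ] is assumed.

**Borrowed ideas.** Pruning partial solutions by Gaussian elimination is the rank-based approach of [BCKN]. The proximity argument in Section 3 is that of [CGST]. Lemma 3(b) corresponds to the description of pattern domains in [NSZ]. Lemma 6 adapts lattice and polynomial arguments from [NSuZ, BGG, NNSZ]. Lemma 7 uses the determinant method of [Lov, CGM]. The language of unimodular systems follows [DG].

## 2. Background

A *system* is a finite set $F\subseteq\mathbb Z^n$ with $0\in F=-F$. Its *size* is its number of nonzero pairs $\pm e$. A *basis* is a maximal linearly independent subset. The system is *unimodular* if its elements have coordinates in $\{0,\pm1\}$ with respect to every basis.

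Fix a basis, and write the coordinates of the remaining nonzero pairs as rows. This gives a *matrix of $F$*, whose number of rows plus columns is the size of $F$. The system is unimodular exactly when this matrix is TU. Pivoting, and permuting or negating rows and columns, give other matrices of the same system.

Let $F$ be unimodular. Consider a polyhedron of linear forms $y$ on $\operatorname{span}F$, defined by integer upper bounds on some of the values $y(e)$, $e\in F$. We use two standard facts.

- **(U1)** Its vertices are integral on $F$ (Hoffman–Kruskal).
- **(U2)** Each edge or extreme ray has a direction $g$ with $g(F)\subseteq\{0,\pm1\}$. Indeed, the direction vanishes on all but one element of some basis, so it is a multiple of a coordinate function.

A *triangle* of $F$ is a triple $\tau=(t_1,t_2,t_3)\in F^3$ with sum zero. Degenerate triangles $(e,-e,0)$ are allowed, including $e=0$. We write $y(\tau)=(y(t_1),y(t_2),y(t_3))$. We call $F_1\cup F_2$ the *sum of $F_1$ and $F_2$ along $\tau$* if $\tau$ is a triangle of both systems and

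$$\operatorname{span}F_1\cap\operatorname{span}F_2=\operatorname{span}\tau .$$

Suppose one representative of each nonzero pair of $F$ is identified with an arc of a connected digraph, bijectively. Consider the arc vectors $(y(e))_e$ of the linear forms $y$ that are integral on $F$.

- $F$ has *potential type* if these are exactly the vectors $(\pi(w)-\pi(v))_{vw}$ for integer node potentials $\pi$.
- $F$ has *flow type* if they are exactly the integer circulations.

**Theorem 2 (Seymour [Sey]; for the algorithm see [Sch, §19.4 and Chapter 20] or [Tru]).**

*(i) A sum of two unimodular systems is unimodular.*

*(ii) Given a unimodular system $F$ of size $s>10$, one can find one of the following in polynomial time:*

- *a digraph showing that $F$ has potential type or flow type;*
- *unimodular systems $F_1,F_2\subseteq\operatorname{span}F$ that have a sum containing $F$, and whose sizes satisfy $s_1,s_2<s$ and $s_1+s_2\le s+6$.*

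*Translation from the matrix form.* The usual statement concerns a TU matrix $M$ with more than ten rows plus columns. Either $M$ or $M^\top$ is a network matrix, which gives flow type or potential type respectively. Otherwise, after pivots, permutations and sign changes, $M$ is a 1-, 2- or 3-sum of two TU matrices, each with fewer rows plus columns. Blocks may be empty. Conversely, all such sums are TU. The 3-sum is

$$\begin{pmatrix}A&a&a\\ c^\top&0&1\end{pmatrix}\oplus_3\begin{pmatrix}0&1&f^\top\\ g&g&B\end{pmatrix}=\begin{pmatrix}A&af^\top\\ gc^\top&B\end{pmatrix}. \tag{2}$$

The 2-sum of $(A\ \ a)$ and $\binom{f^\top}{B}$ is the right-hand side with $g=0$ and $c=0$. The 1-sum of $A$ and $B$ also has $a=0$ and $f=0$.

Put $t_1=(0,f)$, $t_2=(c,0)$ and $t_3=-t_1-t_2$. Let $F_1$ consist, up to sign, of $0$, the $t_i$, the upper rows of the sum, and the unit vectors of its left columns. Define $F_2$ in the same way from the lower rows and right columns. Their spans meet in $\operatorname{span}\tau$, and their sizes are at most those of the summands.

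Express $F_1$ in terms of its unit vectors and $t_1$. Its other elements have the rows $(A\ \ a)$, $(c^\top\ 0)$ and $(c^\top\ 1)$, where the last column is dropped if $t_1=0$. These rows form a TU matrix if and only if the first matrix in (2) is TU. To see this, take a minor containing both of the nearly equal rows or columns, subtract one from the other, and expand. The same applies to $F_2$. This gives (ii).

For (i), choose bases of $F_1$ and $F_2$ that extend a common basis of $\tau$. Their union then has a matrix of the form (2), with $f$ and $c$ unit or zero vectors, and the same equivalence shows that the summands are TU.

## 3. Preparation

**Making the numbers small.** Use Tardos's algorithm to find an integer solution of $Tx\le b$. If there is none, stop. Otherwise translate it to the origin and shift $R$ accordingly, so that $b\ge0$. Let $E_0$ be the unimodular system formed by $0$, the rows of $T$, the unit vectors, and their negatives. Put

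$$P=\{x\in\mathbb R^n: Tx\le b,\ \|x\|_\infty\le mn\}.$$

If (1) has a solution $x$, then it has one in $P$. To see this, consider the cone

$$C=\{z: e^\top z\ge0\text{ for all }e\in E_0\text{ with }e^\top x\ge0\}.$$

It is pointed and contains $x$. By Carathéodory's theorem and (U2), we have $x=\sum_{i=1}^n\lambda_ig_i$ with $\lambda_i\ge0$ and $g_i\in C\cap\{0,\pm1\}^n$. The integer vector

$$x'=x-m\sum_i\lfloor\lambda_i/m\rfloor g_i$$

is congruent to $x$ modulo $m$ and has $\|x'\|_\infty\le mn$. For each row $e$ of $T$, the value $e^\top x'$ lies between $0$ and $e^\top x$. Hence $x'\in P$.

Put $K=mn^2$. Replacing each $b_i$ by $\min(b_i,K)$ does not change $P$, so $P$ has a description with $\operatorname{poly}(n+k)$ bits.

**The decomposition tree.** Apply Theorem 2(ii) recursively to $E_0$. Each leaf of the resulting binary tree has size at most 10, potential type, or flow type.

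A system of size $s$ produces at most $\max(1,s-6)$ leaves, by induction. Indeed, if $s_1,s_2\ge7$, there are at most $s_1+s_2-12\le s-6$ leaves. Otherwise there are at most $1+(s-7)$.

Now replace the system at each node by the union of the leaves below it. This enlarges each system without changing its span. By Theorem 2(i), every inner node is now unimodular and *equal* to the sum of its children. The root $E$ contains the unit vectors, so $E\subseteq\{0,\pm1\}^n$.

**Points.** For $e\in E$, compute $u(e)=\max_{x\in P}e^\top x$. This is an integer in $[0,K]$. For each node $F$, let

$$P(F)=\{y\text{ linear on }\operatorname{span}F:\ y(e)\le u(e)\text{ for all }e\in F\}.$$

Let $V(F)$ be the set of $y\in P(F)$ that are integral on $F$. We call these the *points* of $F$. Their values on $F$ lie in $[-K,K]$.

Identifying $x$ with the form $e\mapsto e^\top x$, we have $V(E)=P\cap\mathbb Z^n$. If $F$ is the sum of $F_1$ and $F_2$ along $\tau$, then $V(F)=V(F_1)\bowtie V(F_2)$, where

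$$X_1\bowtie X_2=\{(y_1,y_2)\in X_1\times X_2:\ y_1(\tau)=y_2(\tau)\}.$$

**Lemma 3.** *Let the node $F$ be the sum of its children $F_1,F_2$ along $\tau$.*

*(a) Every triangle of $F$ is a triangle of $F_1$ or of $F_2$.*

*(b) The set $W=\{y(\tau):y\in V(F_i)\}$ is the same for $i=1$ and $i=2$.*

*Proof.* (a) Two members of the triangle lie in the same child, say $F_1$. If the third member $e$ is not in $F_1$, then $e\in F_2\cap\operatorname{span}\tau$. So $e$ is a $\{0,\pm1\}$-combination of a basis of $\tau$. It is not $0$ or $\pm t_j$, since these lie in $F_1$. Thus $\tau$ has rank two and $e=\pm(t_1-t_2)=\pm(2t_1+t_3)$. This contradicts the unimodularity of $F_2$.

(b) Let $Q_i$ be the image of $P(F_i)$ under $y\mapsto y(\tau)$. It is a polygon, possibly a segment or a point, in the plane $q_1+q_2+q_3=0$. Each edge of $Q_i$ is parallel to the image of an edge of $P(F_i)$. By (U2), it has a direction in $\{0,\pm1\}^3$ with sum zero, so some coordinate is constant along it.

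Hence $Q_i$ is cut out of the plane by upper and lower bounds on the three coordinates. The tight bounds are $-u(-t_j)\le q_j\le u(t_j)$, because points of $P$ attain them. So $Q_1=Q_2$. By (U1), every integer point of $Q_i$ is the image of a point of $V(F_i)$. ∎

## 4. Test sets

Let $p$ be the prime dividing $m$, and put $d=m-1$. A function $h:V(F)\to\mathbb F_p$ has *low degree* if it is a sum of functions, each depending only on the values of $y$ on at most $d$ triangles of $F$. A set $X\subseteq V(F)$ is a *test set* if every low-degree function that vanishes on $X$ vanishes on all of $V(F)$.

An *event* prescribes integer values in $[-K,K]$ on at most $d$ triangles. There are at most $N=(n+k)^{O(m)}$ events at each node. Let $\mu(y)$ be the vector over $\mathbb F_p$ indicating which events $y$ satisfies.

The low-degree functions are exactly the functions $y\mapsto\lambda^\top\mu(y)$. So $X$ is a test set if and only if $\mu(X)$ spans the same space as $\mu(V(F))$. In particular, Gaussian elimination *prunes* any given test set to one with at most $N$ points.

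**Lemma 4.** *If (1) is feasible, every test set for the root $E$ contains a solution.*

*Proof.* Work in the ring $\mathbb F_p[\omega]/(\omega^m-1)$. Since $m$ is a power of $p$, we have $(\omega-1)^m=0$. Therefore

$$\omega^{\gamma^\top x}=\prod_{j=1}^n\bigl(1+(\omega^{\gamma_jx_j}-1)\bigr)=\sum_{|J|\le d}\ \prod_{j\in J}(\omega^{\gamma_jx_j}-1),$$

because every factor on the right is divisible by $\omega-1$. Add up the coefficients of $\omega^r$ for $r\in R$. This expresses the indicator of $\gamma^\top x\in R$ as a sum of functions of at most $d$ coordinates.

Each coordinate is determined by a degenerate triangle, so the indicator has low degree. By Section 3 it is nonzero somewhere on $V(E)$. Hence it is nonzero somewhere on the test set. ∎

**Lemma 5 (gluing).** *Let the node $F$ be the sum of its children $F_1,F_2$ along $\tau$. If $X_1,X_2$ are test sets for $F_1,F_2$, then $X_1\bowtie X_2$ is a test set for $F$.*

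*Proof.* Let $h$ have low degree and vanish on $X_1\bowtie X_2$. We first show that $h$ vanishes on $V(F_1)\bowtie X_2$. Fix $(y_1,y_2)$ in this set.

Let $W$ be as in Lemma 3(b). For each $q\in W$, the indicator of $y(\tau)=q$ is a nonzero low-degree function on $V(F_2)$. So we can choose a point $\sigma(q)\in X_2$ with value $q$ on $\tau$. For $q=y_2(\tau)$, choose $\sigma(q)=y_2$. Define

$$h'(z)=h\bigl(z,\sigma(z(\tau))\bigr)\qquad\text{for }z\in V(F_1).$$

Each summand of $h$ depends on at most $d$ triangles. By Lemma 3(a), those that are not in $F_1$ are in $F_2$, and their values are now determined by $z(\tau)$. If there are any such triangles, we can replace all of them by the single triangle $\tau$. Hence $h'$ has low degree.

Since $h'$ vanishes on $X_1$, it vanishes on $V(F_1)$. In particular, $h(y_1,y_2)=h'(y_1)=0$.

Now repeat the argument with the sides exchanged, using the test sets $V(F_1)$ and $X_2$. It shows that $h$ vanishes on $V(F_1)\bowtie V(F_2)=V(F)$. ∎

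## 5. The leaves

A leaf of size at most 10 has at most $(2K+1)^{10}$ points, and we list them all. In the other two cases, note that an event involves at most $3d$ arcs, and hence at most $6d$ nodes of the digraph.

**Lemma 6.** *A test set for a leaf of potential type can be computed in polynomial time.*

*Proof.* Fix the potential of one node to be zero. Then $V=V(F)$ is a set of polynomially bounded integer potentials, defined by bounds on differences. It is therefore closed under pointwise minimum and maximum.

For each choice of at most $6d$ nodes and of values at these nodes, put into $X$ the least potential in $V$ with those values, if there is one. There are polynomially many choices. For each, we find the least potential by minimizing $\sum_v\pi(v)$ in a linear program.

Let $h\ne0$ have low degree, and let $\pi\in V$ be pointwise minimal with $h(\pi)\ne0$. We show that $\pi\in X$.

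Let $\pi_1,\dots,\pi_\ell$ be the maximal elements of $\{\pi'\in V:\pi'\le\pi,\ \pi'\neq\pi\}$. For $i\ne j$ we have $\max(\pi_i,\pi_j)=\pi$. So the nonempty sets $S_j=\{v:\pi_j(v)<\pi(v)\}$ are pairwise disjoint. For $J\subseteq\{1,\dots,\ell\}$, let $\pi_J\in V$ be the minimum of $\pi$ and all $\pi_j$ with $j\in J$. By the minimality of $\pi$,

$$\sum_J(-1)^{|J|}h(\pi_J)=h(\pi)\ne0.$$

Suppose $\ell>6d$. Then the nodes of any event miss some $S_j$, and the contributions of that event cancel in pairs $J,\ J\cup\{j\}$. The sum would be zero. Hence $\ell\le6d$.

Pick $v_j\in S_j$ for each $j$. The least potential in $V$ that agrees with $\pi$ at $v_1,\dots,v_\ell$ is at most $\pi$, and it is not below any $\pi_j$. So it equals $\pi$, and $\pi\in X$. ∎

**Lemma 7.** *A test set for a leaf of flow type can be computed in randomized polynomial time.*

*Proof.* It suffices to solve the following search problem: given $h=\lambda^\top\mu$, find a point with $h(y)\ne0$ if there is one.

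Indeed, start with $X=\emptyset$, and run the search for each $\lambda$ in a basis of $\mu(X)^\perp$. If no point is found, then $X$ is a test set. Otherwise add one such point to $X$ and repeat. Each addition raises the rank of $\mu(X)$, so there are at most $N$ additions.

*A polynomial for the search.* Replace each arc $e$ by $u(e)$ forward copies and $u(-e)$ reverse copies. Call the new arc set $\Omega$. For $Y\subseteq\Omega$, let $y_Y(e)$ be the number of forward copies of $e$ in $Y$ minus the number of reverse copies. Call $Y$ *balanced* if its in-degree equals its out-degree at every node. Then $V(F)=\{y_Y:Y\text{ balanced}\}$.

Let $Z$ be the $\Omega\times\Omega$ matrix whose $(\alpha,\beta)$ entry is a new indeterminate if the head of $\alpha$ is the tail of $\beta$, and zero otherwise. The monomials of the principal minor $\det Z[Y]$ correspond to the permutations of $Y$ that send each arc to an arc leaving its head. Such a permutation exists exactly when $Y$ is balanced. Each monomial determines both $Y$ and the permutation. As usual, $\det Z[\emptyset]=1$.

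It follows that, for $\Omega'\subseteq\Omega$, there is no cancellation in

$$H_{\Omega'}=\sum_{Y\subseteq\Omega'\text{ balanced}}h(y_Y)\det Z[Y].$$

Thus $H_{\Omega'}\ne0$ if and only if some balanced $Y\subseteq\Omega'$ has $h(y_Y)\ne0$.

If $H_\Omega\ne0$, delete arcs one at a time as long as the polynomial stays nonzero. The resulting minimal set $\Omega'$ is itself balanced and has $h(y_{\Omega'})\ne0$. So it remains to test whether $H_{\Omega'}$ is zero.

*Evaluating the polynomial.* Work in an extension field of $\mathbb F_p$ of polynomial size, with more than $2|\Omega|+2K+1$ elements. By linearity, it suffices to evaluate $H_{\Omega'}$ when $h$ is the indicator of one event. Unless it is contradictory, the event has the form $y(e_j)=c_j$ for $j=1,\dots,\ell$, where the $e_j$ are distinct arcs and $\ell\le3d$.

Let $D$ be the diagonal matrix with a variable $s_j$ on the forward copies of $e_j$, with $s_j^{-1}$ on the reverse copies, and with $1$ elsewhere. Then

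$$\det\bigl((I+DZ)[\Omega']\bigr)=\sum_{Y\subseteq\Omega'}\det Z[Y]\ \prod_{j=1}^{\ell}s_j^{\,y_Y(e_j)}.$$

So $H_{\Omega'}$ is the coefficient of $\prod_js_j^{c_j}$. After we substitute field elements into $Z$, the left side is a Laurent polynomial in at most $3d$ variables, with exponents in $[-K,K]$. We find its coefficients by interpolation in polynomial time.

Finally, $H_{\Omega'}$ has degree at most $|\Omega|$. By the Schwartz–Zippel lemma, if it is nonzero, then its value at a uniformly random point is nonzero with probability at least $1/2$. Repetition makes the error exponentially small. ∎

## 6. Proof of Theorem 1

The algorithm has four steps.

1. Compute $P$, the tree, and the bounds $u$ as in Section 3.
2. Compute a test set at each leaf as in Section 5, and prune it.
3. Moving up the tree, form $X_1\bowtie X_2$ at each inner node, and prune it.
4. If a point in the set at the root satisfies the congruence, undo the translation and return it. Otherwise report that (1) is infeasible.

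*Running time.* The initial linear program, the translation, the truncation of $b$, and the reductions modulo $m$ take strongly polynomial time. All later data have $\operatorname{poly}(n+k)$ bits. The tree has $O(n+k)$ nodes, and each set $X_1\bowtie X_2$ has at most $N^2$ points. So the remaining work takes time $(n+k)^{O(m)}$.

*Correctness.* Randomness is used only in the zero tests of Lemma 7. Let $L$ be a polynomial bound on their total number, and repeat each test $n+\lceil\log_2L\rceil$ times. With probability at least $1-2^{-n}$, all tests are correct. In that case the set at the root is a test set by Lemma 5. By Lemma 4, it contains a solution if (1) has one.

We also check every point returned by a search, and discard it if it is invalid. So even if a test errs, the time bound holds and every stored element is a point of its node. The algorithm never returns a false solution. ∎

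## 7. An extension, and limits

The congruence was used only in Lemma 4 and, through $x'\equiv x\pmod m$, in Section 3. Both arguments work for a constraint $\sum_jx_j\gamma_j\in R$ in any abelian group $G$ of prime power order $m$.

Indeed, if $G=\prod_i\mathbb Z/m_i$, then $\mathbb F_p[G]=\mathbb F_p[\omega_1,\omega_2,\dots]/((\omega_i-1)^{m_i})_i$. Since $\sum_i(m_i-1)<m$, every product of $m$ elements of the form $g-1$ with $g\in G$ is zero, and this is all that Lemma 4 needs.

A matrix of full column rank is *strictly $\Delta$-modular* if all its maximal minors lie in $\{0,\pm\Delta\}$. By [NNSZ, Lemma 3], an integer program with such a matrix reduces in strongly polynomial time to a TU problem with a constraint in an abelian group of order $\Delta$. This gives the following, previously known for $\Delta\le4$.

**Corollary 8.** *For every fixed prime power $\Delta$, feasibility of strictly $\Delta$-modular integer programs can be decided in randomized strongly polynomial time.*

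We do not treat optimization or groups whose order is not a prime power. For such groups, the result of [NNSZ] on three forbidden elements is not implied by ours.
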